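\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\codim}{codim}
\newcommand{\kb}{\overline{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Local zeta functions and log canonical thresholds]
{Local zeta functions in positive characteristic, log canonical
thresholds and rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the abscissa of convergence of the Igusa local zeta function
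$Z(s,\fa)$ over $\mathbb{F}_q((t))$, for an arbitrary non-zero ideal
$\fa\subset\mathbb{F}_q[x_1,\dots,x_n]$ vanishing at the origin. It equals
$-\lct_0(\fa)$, where the log canonical threshold is computed over the algebraic
closure of $\mathbb{F}_q$. More precisely, the number of solutions modulo $t^m$
which reduce to the origin is $q^{(n-\lct_0(\fa))m+o(m)}$. This holds for every
$q$ and every $n$, with no extension of the ground field and no resolution of
singularities. The main step replaces a divisor over the origin by a valuation
whose residue field has an $\mathbb{F}_q$-rational place.
\end{abstract}

\maketitle

\section{Introduction}

Let $k=\mathbb{F}_q$ be a finite field of characteristic $p$, let $K=k((t))$ and
$O=k[[t]]$, and put $|z|=q^{-\ord z}$ for $z\in K$. Let $f_1,\dots,f_l$ be
non-zero polynomials in $k[x]=k[x_1,\dots,x_n]$ which vanish at the origin. The
Igusa local zeta function of the ideal $\fa=(f_1,\dots,f_l)$ at the origin is
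\begin{equation*}
Z(s,\fa):=\int_{(tO)^n}\max_i|f_i(x)|^s\,|dx|,\qquad \operatorname{Re}(s)>0,
\end{equation*}
where the Haar measure $|dx|$ gives mass one to $O^n$. It carries the same
information as the numbers
\begin{equation*}
N_m:=\#\{x\in(tO/t^mO)^n\mid f_1(x)\equiv\dots\equiv f_l(x)\equiv0\bmod t^m\}.
\end{equation*}

Over a $p$-adic field, resolution of singularities shows that local zeta
functions are rational in $q^{-s}$ \cite{I}, \cite{D}. It also shows that the
abscissa of convergence is at most $-\lct_0(\fa)$, where $\lct_0$ is the log
canonical threshold, and that equality holds after a suitable finite extension
of the field, the integral being taken over a small neighbourhood of the origin
\cite{VZ}. The extension serves to put a rational point on a divisor computing
the threshold. In positive characteristic, rationality is known when a
resolution is available, and for special classes such as the non degenerate
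polynomials \cite{ZG}. For a general polynomial not even the abscissa of
convergence, that is, the rate of growth of $N_m$, was known. Glazer and Hendel
\cite{GH} recently bounded it from above by $-1/\operatorname{mult}_0(\fa)$.

The purpose of this paper is to find this rate of growth. We prove that
\begin{equation}\label{eq:main}
N_m=q^{(n-\lct_0(\fa))m+o(m)},
\end{equation}
so that the abscissa of convergence of $Z(s,\fa)$ is exactly $-\lct_0(\fa)$ (see
Theorem \ref{main}). The threshold is the geometric one, defined by all the
divisors over an algebraic closure of $k$, while the solutions are counted over
$k$ itself, however small $q$ may be.

The principal assertion in (\ref{eq:main}) is the lower bound. It is an
existence theorem for rational points, and for homogeneous ideals it contains
Chevalley's theorem on forms of small degree (see Corollary \ref{chevalley}). We
deduce it from the following fact. Given a divisor $E$ over the origin, there is
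a real valuation of $k(x)$ which is at least as large as $\ord_E$ on $k[x]$, whose
log discrepancy is at most that of $E$, and whose residue field has a
$k$-rational place (see Theorem \ref{rational}).

The analogue of (\ref{eq:main}) for the dimensions of jet schemes is due to
Musta\c{t}\u{a} \cite{M}, and to Zhu \cite{Zh} in positive characteristic. It
does not give the number of points, since the dimension grows while $q$ stays
fixed, and the components of a jet scheme need not be defined over $k$. The
closest results on rational points known to us are Esnault's theorem on smooth
varieties with trivial Chow group of zero-cycles \cite{E}, and the theorems of
Gongyo, Nakamura and Tanaka on log Fano threefolds and their non-klt loci for
$p>5$ \cite{GNT}, \cite{NT}. The latter rest on the minimal model program.

Our proof uses Temkin's inseparable local uniformization \cite{T1}, de Jong's
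alterations \cite{dJ}, Zhu's theorem and Esnault's argument. The log discrepancy
of a valuation is measured by Jacobians, as in Temkin's K\"ahler seminorm
\cite{T2} (see also \cite{Ca}), and compactness of spaces of valuations is used
as in \cite{JM}. The idea of obtaining a Galois invariant valuation from
convexity is modelled on the uniqueness theorem of Xu and Zhuang \cite{XZ} in
characteristic zero. Here the convexity comes from letting two jets collide, and
the same collision produces rational curves, in the spirit of Mori's bend and
break.

Formula (\ref{eq:main}) fails in general if the coefficients of the $f_i$ are
allowed to depend on $t$ (see subsection \ref{fails}). We do not prove that
$Z(s,\fa)$ is rational. Whenever it is, our result identifies its largest real
pole.

Section 2 collects the facts on cylinders and alterations that we need. Section 3
works out three examples. In section 4 we introduce the valuations of bounded
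discrepancy and attach large cylinders of arcs to them. In section 5 we construct
the valuations with rational places. The main result is proved in section 6.

\section{Preliminaries}

We fix an algebraically closed field $\Omega$ of infinite transcendence degree
over $k$, and let $\kb\subset\Omega$ be the algebraic closure of $k$. The letter
$k_0$ stands for $k$ or $\kb$, and the letter $L$ for $k$ or $\Omega$. When both
appear, we assume $k_0\subseteq L$. The ring, the maximal ideal and the residue
field of a valuation $w$ are denoted by $O_w$, $\fm_w$ and $\kappa(w)$. Varieties
are integral. For an $n$-tuple of polynomials $y=(y_1,\dots,y_n)$ we put
$J_y:=\det(\partial y_i/\partial x_j)$.

\subsection{Cylinders}

An \textit{arc} is an element of $L[[t]]^n$. A \textit{cylinder} is the inverse
image of a subset of $(L[t]/t^N)^n$, which is required to be constructible if
$L=\Omega$. For $L=\Omega$, its codimension is that of this subset. For $L=k$ we
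put
\begin{equation*}
\codim C:=-\log_q\int_C|dx|.
\end{equation*}
In both cases a \textit{box} $\prod_i(b_i+t^{a_i}L[[t]])$, with $b_i\in L[[t]]$
and $a_i\geq0$, has codimension $\sum_ia_i$. The next lemma is a form of the
change of variables formula (cf.\ \cite[Lemma 3.4]{DL}).

\begin{lemma}\label{change}
Let $y\in L[x]^n$ satisfy $J_y\neq0$, and put $d=\prod_i\deg y_i$. Let $C$ be a
cylinder on which $\ord J_y$ has a constant value $e<\infty$, and let $B$ be a
box.
\begin{enumerate}
\item If $y(C)\subseteq B$, then $\codim C\geq\codim B-e-\log_qd$.
\item If $y(C)\supseteq B$, then $\codim C\leq\codim B-e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $N>2e$ such that $C$ and $B$ are defined modulo $t^{N-e}$, and fix
$b\in L[[t]]^n$. By Hensel's lemma, any $\xi\in C$ with $y(\xi)\equiv b\bmod t^N$
is congruent modulo $t^{N-e}$ to some $\xi'\in C$ with $y(\xi')=b$. By B\'ezout's
theorem there are at most $d$ such $\xi'$. For $\xi\equiv\xi'\bmod t^{N-e}$ the
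congruence $y(\xi)\equiv b\bmod t^N$ reads $dy(\xi')(\xi-\xi')\equiv0\bmod t^N$,
and its solutions modulo $t^N$ form an affine space of dimension $e$ over $L$.
Hence every non-empty fibre of the map induced by $y$ on $C$ modulo $t^N$ is a
union of at most $d$ affine spaces of dimension $e$. Both assertions follow.
\end{proof}

\subsection{The log canonical threshold}

By a \textit{divisor over the origin} we mean a prime divisor $E$ on a normal
variety with a birational morphism to $\mathbb{A}^n_{\kb}$ which maps $E$ to $0$.
Its log discrepancy is $A(E):=1+\ord_E(dx_1\wedge\dots\wedge dx_n)$. We put
$\ord_E(\fa)=\min_i\ord_E(f_i)$ and
\begin{equation*}
\lct_0(\fa):=\inf_E\frac{A(E)}{\ord_E(\fa)}.
\end{equation*}

\begin{lemma}[Zhu]\label{zhu}
If $C\subseteq(t\Omega[[t]])^n$ is a cylinder on which $\ord f_i\geq m$ for all
$i$, then $\codim C\geq m\lct_0(\fa)$.
\end{lemma}

\begin{proof}
The cylinder of all such arcs is closed and is defined over $\kb$. By
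\cite[Theorem A]{Zh}, the order of vanishing at the generic point of any of its
irreducible components has the form $e\ord_E$, and the codimension of the
component is at least $eA(E)$. Here $E$ is a divisor over the origin, and
$e\ord_E(\fa)\geq m$.
\end{proof}

\subsection{Alterations and rational points}\label{alter}

We use two substitutes for resolution of singularities.

\smallskip
\noindent(T) (Temkin, \cite[Theorem 1.3.2]{T1}.) Let $w$ be a valuation of
$k_0(x)$, of any rank, which is trivial on $k_0$, and let $\Phi\subset O_w$ be
finite. There exist a finite purely inseparable extension $F$ of $k_0(x)$ and a
smooth $k_0$-algebra $B$ with field of fractions $F$, such that
$\Phi\subset B\subseteq O_{w'}$, where $w'$ is the extension of $w$ to $F$.

\smallskip
\noindent(J) (de Jong, \cite[Theorem 5.13, Corollary 5.15]{dJ}.) Let $X$ be a
projective variety over a perfect field. There exist a smooth projective variety
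$Y$, a finite group $\Gamma$ acting on $Y$, and a surjective morphism
$Y/\Gamma\to X$ inducing a finite purely inseparable extension of function
fields.

\smallskip
A point of $X(\Omega)$ will be called \textit{generic} if it lies over the generic
point of $X$. The following lemma is Esnault's theorem \cite{E} for quotient
varieties (see also \cite{BE}). We recall the argument.

\begin{lemma}\label{esnault}
Let $\Gamma$ be a finite group acting on a smooth projective variety $Y$ over $k$.
Suppose that $X=Y/\Gamma$ is geometrically integral, and that any two generic
points of $X(\Omega)$ are rationally equivalent on $X_\Omega$. Then
$\#X(k)\equiv1\bmod q$.
\end{lemma}

\begin{proof}
We may assume $\dim X>0$. Fix $y_0\in Y(\kb)$. By taking two independent generic
points and specializing one of them \cite[\S20.3]{F}, we see that every generic
point of $X(\Omega)$ is rationally equivalent to the image of $y_0$. Since
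$CH_0(Y_\Omega)^\Gamma_{\mathbb{Q}}=CH_0(X_\Omega)_{\mathbb{Q}}$
\cite[Example 1.7.6]{F}, the cycle $\sum_\gamma(\gamma\zeta-\gamma y_0)$ is
torsion for the generic point $\zeta$ of each component of $Y_{\kb}$. Spreading
out as in \cite{BS}, we get
\begin{equation*}
\sum_{\gamma\in\Gamma}\operatorname{graph}(\gamma)
=Y_{\kb}\times\sum_{\gamma\in\Gamma}\gamma y_0+\Theta
\quad\text{in }CH_*(Y_{\kb}\times Y_{\kb})_{\mathbb{Q}},
\end{equation*}
with $\Theta$ supported on $D\times Y_{\kb}$ for a divisor $D$. Let $D'\to D$ be
the disjoint union of smooth projective alterations of the components of $D$.
Then $\Theta$ lifts to $D'\times Y_{\kb}$. Letting these correspondences act on
$\ell$-adic cohomology, we find that, for $i>0$, the space
$H^i(X_{\kb})=H^i(Y_{\kb})^\Gamma$ lies in the image of the Gysin map
$H^{i-2}(D')(-1)\to H^i(Y_{\kb})$. This map commutes with a power of Frobenius.
Therefore each eigenvalue of Frobenius on $H^i(X_{\kb})$, $i>0$, is $q$ times an
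algebraic integer, and the trace formula gives the congruence.
\end{proof}

\section{Model cases}

The first two examples show, in their simplest form, the two difficulties met in
the proof of the lower bound. The third shows why the coefficients must be
constant.

\subsection{Norm forms}

Let $f$ be the norm form of $\mathbb{F}_{q^n}/\mathbb{F}_q$, with $n\geq2$. Over
$\kb$ it is a product of $n$ independent linear forms, so $\lct_0(f)=1$. The $n$
conjugate hyperplanes have no $K$-point except the origin. Nevertheless
$|f(x)|=\max_i|x_i|^n$, and
\begin{equation*}
Z(s,f)=\frac{(1-q^{-n})q^{-n(1+s)}}{1-q^{-n(1+s)}}
\end{equation*}
has a pole at $-1$. This pole comes from the order of vanishing at the origin,
which is a Galois invariant average of the $n$ hyperplanes.

\subsection{Cones over smooth hypersurfaces}

Let $f\in k[x]$ be a form of degree $d$ defining a smooth projective
hypersurface, and let $N$ be the number of its zeros in $k^n\smallsetminus\{0\}$.
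Then $\lct_0(f)=\min\{1,n/d\}$. Homogeneity and Hensel's lemma give
\begin{equation*}
Z(s,f)=\frac{q^{-2n-ds}}{1-q^{-n-ds}}
\left(q^n-1-N+N\frac{(1-q^{-1})q^{-s}}{1-q^{-1-s}}\right).
\end{equation*}
If $d<n$, the abscissa of convergence is $-1$ if and only if $N>0$. Here Galois
invariance is not enough. A rational point is needed, and Chevalley's theorem
provides it.

\subsection{A polynomial with non-constant coefficients}\label{fails}

This example is taken from \cite{GH}. If $q\equiv3\bmod4$, the form
$f=x_1^2+x_2^2+tx_3^2$ is anisotropic over $K$, so $|f(x)|$ is comparable with
$\max_i|x_i|^2$. The abscissa of convergence is $-3/2$, although the log
canonical threshold is $1$.

\section{Valuations of bounded discrepancy}

In this section we show that a valuation of discrepancy at most $c$ gives rise,
at every large scale $m$, to a cylinder of codimension at most $cm+o(m)$. The
cylinder exists over $L$ as soon as the valuation has a place with values in $L$.

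\subsection{The spaces $\cV_c$}

Let $\cS(k_0)$ be the set of maps $v:k_0[x]\to[0,\infty]$ such that
\begin{equation*}
v(gh)=v(g)+v(h),\qquad v(g+h)\geq\min\{v(g),v(h)\},\qquad v(0)=\infty,
\end{equation*}
and such that $v(g)=0$ whenever $g(0)\neq0$. Since $k_0[x]$ is countable,
pointwise convergence makes $\cS(k_0)$ a compact metrizable space. We write
$u\geq v$ if $u(g)\geq v(g)$ for all $g$, and we call $v$ \textit{centered} if
$v(x_i)>0$ for all $i$.

\begin{definition}
Let $c\geq0$. An element $v\in\cS(k_0)$ has \textit{discrepancy at most} $c$ if
\begin{equation*}
v(y_1)+\dots+v(y_n)\leq v(J_y)+c\quad\text{for every }y\in k_0[x]^n.
\end{equation*}
These elements form a closed subset $\cV_c(k_0)$ of $\cS(k_0)$.
\end{definition}

\begin{example}\label{divisor}
If $E$ is a divisor over the origin, then $\ord_E\in\cV_{A(E)}(\kb)$. Indeed, when
$J_y\neq0$ the form
\begin{equation*}
\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_n}{y_n}
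=\frac{J_y}{y_1\cdots y_n}\,dx_1\wedge\dots\wedge dx_n
\end{equation*}
has at most a simple pole along $E$.
\end{example}

\begin{lemma}
If $v\in\cV_c(k_0)$, then $v(g)\leq c\deg g$ for $g\neq0$. In particular $v$
extends to a real valuation of $k_0(x)$.
\end{lemma}

\begin{proof}
We use induction on the degree. If all the partial derivatives of $g$ vanish,
then $g$ is a $p$-th power. If $\partial g/\partial x_i\neq0$, the tuple obtained
from $x$ by replacing $x_i$ with $g$ gives $v(g)\leq v(\partial g/\partial x_i)+c$.
\end{proof}

\subsection{Approximation by arcs}

Let $v\in\cV_c(k_0)$ be non-trivial. An $L$-\textit{place} of $v$ consists of a
valuation $w$ of $k_0(x)$, with $k_0\subset O_w\subseteq O_v$ and
$x_1,\dots,x_n\in\fm_w$, together with a $k_0$-homomorphism $\iota:O_w\to L$ with
kernel $\fm_w$. Given a finite set $H$ of non-zero polynomials in $k_0[x]$, we say
that an arc $\xi$ is an $(H,\eta,m)$-\textit{approximation} of $v$ if
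\begin{equation*}
|\ord h(\xi)-mv(h)|\leq\eta m\quad\text{for all }h\in H.
\end{equation*}

\begin{proposition}\label{arc}
Let $(w,\iota)$ be an $L$-place of $v$, let $H$ be as above, let $\Phi\subset O_w$
be finite, and let $\eta>0$. For every large $m$ there is an
$(H,\eta,m)$-approximation $\xi\in(tL[[t]])^n$ of $v$ such that $\varphi(\xi)$ is
defined and lies in $\iota(\varphi)+tL[[t]]$, for all $\varphi\in\Phi$.
\end{proposition}

\begin{proof}
We add to $H$ denominators of the elements of $\Phi$, and a polynomial $h_0$ with
$v(h_0)>0$. Fix a large integer $N$. For each $h\in H$ choose an integer $a$ with
$a<Nv(h)/v(h_0)<a+2$. The functions $h^Nh_0^{-a}$ and $h^{-N}h_0^{a+2}$ lie in
$\fm_v\subseteq\fm_w$. We add them and the $x_i$ to $\Phi$, and take $B$ as in (T).

Since $L$ is perfect, $\iota$ extends to $O_{w'}$ and gives an $L$-point of
$\operatorname{Spec}B$. The completed local ring of $B\otimes_{k_0}L$ at this point
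is a ring $L[[z_1,\dots,z_n]]$, into which $B$ embeds by flatness. We substitute
for the $z_i$ elements of $tL[[t]]$ at which $\prod_{h\in H}h$ does not vanish. The
images of the $x_i$ form an arc $\xi\in(tL[[t]])^n$ with the required values
$\varphi(\xi)$ modulo $t$. Moreover $e:=\ord h_0(\xi)$ is positive and finite, and
\begin{equation*}
\left|\frac{\ord h(\xi)}{e}-\frac{v(h)}{v(h_0)}\right|<\frac2N
\quad\text{for }h\in H.
\end{equation*}
It remains to replace $t$ by $t^j$, with $j=\lceil mv(h_0)/e\rceil$.
\end{proof}

\subsection{The cylinder around an approximation}

Let $G$ be a finite set of polynomials which do not vanish at the arc $\xi$. We
denote by $C(\xi,G)$ the cylinder of the arcs $\xi'$ for which $g(\xi')$ and
$g(\xi)$ have the same initial term, for every $g\in G$.

\begin{proposition}\label{disc}
Let $v\in\cV_c(k_0)$, let $G\subset k_0[x]\smallsetminus\{0\}$ be finite, and let
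$\varepsilon>0$. There exist $H\supseteq G$ and $\eta>0$ such that, for every
large $m$ and every $(H,\eta,m)$-approximation $\xi\in L[[t]]^n$ of $v$,
\begin{equation*}
\codim C(\xi,G)\leq(c+\varepsilon)m.
\end{equation*}
\end{proposition}

\begin{proof}
We choose coordinates $y$ in which $v$ is nearly monomial, and invert the map $y$
on a large box.

\textbf{Choice of $y$.} For $J_y\neq0$ put $a(y)=\sum_iv(y_i)-v(J_y)\leq c$. Fix a
small $\delta>0$, and choose $y$ with $a(y)$ within $\delta$ of its supremum. Put
$J=J_y$ and $\theta_i=y_i\partial/\partial y_i$. We may assume that $G$ contains
$J$ and the $x_i$. If $g$ is a polynomial with $\theta_ig\neq0$, replacing $y_i$
by $g$ changes $a(y)$ into $a(y)+v(g)-v(\theta_ig)$. Hence
$v(\theta_ig)\geq v(g)-\delta$. By taking logarithmic derivatives of quotients,
this inequality extends to all $g\in k_0(x)$.

Since $J\neq0$, the $y_i$ form a $p$-basis of $k_0(x)$. Thus each $g\in k_0(x)$ has
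a unique expansion
\begin{equation*}
g=\sum_{\beta\in\{0,\dots,p-1\}^n}\lambda_\beta(g)^py^\beta.
\end{equation*}
The term of index $\beta$ equals $\prod_i\bigl(1-(\theta_i-\beta_i)^{p-1}\bigr)g$,
and therefore
\begin{equation}\label{eq:orth}
v\bigl(\lambda_\beta(g)^py^\beta\bigr)\geq v(g)-np\delta.
\end{equation}

\textbf{Choice of $H$.} Let $\Lambda$ be the set formed by $G$ and by all the
non-zero functions obtained from it by repeated application of the
$\lambda_\beta$. As in Christol's theorem \cite{Ch}, this set is finite. To see it,
put $\pi=(p-1,\dots,p-1)$, and let $\mathcal{C}$ be the operator $\lambda_\pi$
attached to the $p$-basis $x$. Since the Cartier operator on $n$-forms does not
depend on the coordinates,
\begin{equation*}
\lambda_\beta(h/J)=\mathcal{C}(hy^{\pi-\beta})/J\quad\text{for }h\in k_0[x].
\end{equation*}
The operator $\mathcal{C}$ maps polynomials of degree at most $pD$ to polynomials
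of degree at most $D$. Let $k'$ be a finite field over which $y$ and $G$ are
defined. For large $D$, the finite set $\{h/J\mid h\in k'[x],\ \deg h\leq D\}$
contains $G$ and is stable under the $\lambda_\beta$. So it contains $\Lambda$.

We take $H=G\cup\{y_1,\dots,y_n\}\cup J\Lambda$. Let $\xi$ be an
$(H,\eta,m)$-approximation of $v$, and put $\nu(g)=\ord g(\xi)/m$ for
$g\in R:=k_0[x][1/J]$. If $\eta$ is small enough, (\ref{eq:orth}) gives
\begin{equation*}
\nu\bigl(\lambda_\beta(g)^py^\beta\bigr)\geq\nu(g)-\delta'
\quad\text{for }g\in\Lambda,\qquad\delta':=2np\delta.
\end{equation*}
By iteration, for every power $Q$ of $p$ and every $g\in G$,
\begin{equation}\label{eq:iter}
g=\sum_{\beta\in\{0,\dots,Q-1\}^n}g_\beta^Qy^\beta,\qquad
\nu(g_\beta^Qy^\beta)\geq\nu(g)-\frac{Q-1}{p-1}\,\delta',
\end{equation}
with $g_\beta\in\Lambda\cup\{0\}$.

\textbf{Inversion of $y$.} As $R$ is \'etale over $k_0[y]$, there is a Taylor
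homomorphism $R\to R[[z_1,\dots,z_n]]$, $g\mapsto\sum_\alpha D_\alpha(g)z^\alpha$,
with $D_0(g)=g$, which sends $y_i$ to $y_i+z_i$. For $\alpha\neq0$ let $Q$ be the
least power of $p$ exceeding all the $\alpha_i$, so that $Q\leq p|\alpha|$. Then
$y^\alpha D_\alpha(g_\beta^Qy^\beta)=\binom\beta\alpha g_\beta^Qy^\beta$, and
(\ref{eq:iter}) yields
\begin{equation}\label{eq:taylor}
\nu\bigl(y^\alpha D_\alpha(g)\bigr)\geq\nu(g)-2\delta'|\alpha|
\quad\text{for }g\in G.
\end{equation}

Put $a_i=\ord y_i(\xi)+\lfloor2\delta'm\rfloor+1$. By (\ref{eq:taylor}), for
$g\in G$ the series $\sum_\alpha D_\alpha(g)(\xi)z^\alpha$ converges on
$\prod_it^{a_i}L[[t]]$, and its sum has the same initial term as $g(\xi)$. For $z$
in this set, the sums of the series attached to $x_1,\dots,x_n$ form an arc
$\xi'$. Because the Taylor map is a homomorphism, $g(\xi')$ is the sum of the
series attached to $g$, for every polynomial $g$. Hence $\xi'\in C(\xi,G)$ and
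$y(\xi')=y(\xi)+z$. Lemma \ref{change} (2) now gives
\begin{equation*}
\codim C(\xi,G)\leq\sum_ia_i-\ord J(\xi)
\leq\bigl(c+(n+1)\eta+2n\delta'\bigr)m+n,
\end{equation*}
which proves the proposition when $\delta$ and $\eta$ are small.
\end{proof}

The two propositions combine into the following statement.

\begin{corollary}\label{cylinder}
Let $(w,\iota)$ be an $L$-place of a non-trivial $v\in\cV_c(k_0)$. Let
$G\subset k_0[x]\smallsetminus\{0\}$ and $\Phi\subset O_w$ be finite, and let
$\varepsilon>0$. For every large $m$ there is a $(G,\varepsilon,m)$-approximation
$\xi\in(tL[[t]])^n$ of $v$ such that
$\varphi(\xi)\in\iota(\varphi)+tL[[t]]$ for $\varphi\in\Phi$, and
$\codim C(\xi,G)\leq(c+\varepsilon)m$.
\end{corollary}

\section{Extremal valuations and rational places}

In order to apply Corollary \ref{cylinder} with $L=k$, we need valuations having a
$k$-place. The aim of this section is the following theorem.

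\begin{theorem}\label{rational}
Let $E$ be a divisor over the origin. There exists $v_0\in\cV_{A(E)}(k)$ which has
a $k$-place and satisfies $v_0(g)\geq\ord_E(g)$ for all $g\in k[x]$.
\end{theorem}

The proof, given in subsection \ref{proofrational}, rests on two consequences of a
single degeneration. The first is the existence of averages of valuations. The
second is that the residue fields of the following valuations are rationally
chain connected.

\begin{definition}
A centered element $v\in\cV_c(\kb)$ is \textit{extremal} in $\cV_c(\kb)$ if the
conditions $u\in\cV_c(\kb)$ and $u\geq v$ imply $u=v$.
\end{definition}

\subsection{Collision of two cylinders}\label{collision}

Let $v_1,v_2\in\cV_c(\kb)$ be centered. Choose $\kb$-embeddings
$\kappa(v_i)\to\Omega$. They define $\Omega$-places $(v_i,\iota_i)$. Let
$\mathbf{g}=(g_0,\dots,g_r)$ be non-zero polynomials in $\kb[x]$ such that
$v_i(g_0)=\dots=v_i(g_r)$ for $i=1,2$. The case $r=0$ is allowed. We put
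\begin{equation*}
P_i:=\bigl(1:\iota_i(g_1/g_0):\dots:\iota_i(g_r/g_0)\bigr)\in\mathbb{P}^r(\Omega).
\end{equation*}

Let $G_1\subset G_2\subset\cdots$ be finite sets with union
$\kb[x]\smallsetminus\{0\}$, which contain $x_1,\dots,x_n$ and $g_0,\dots,g_r$. Fix
$j\geq1$. We apply Corollary \ref{cylinder} to $v_1$ and $v_2$, with $G=G_j$,
$\Phi=\{g_1/g_0,\dots,g_r/g_0\}$, $\varepsilon=1/j$ and a common $m=m_j\geq j$. We
obtain arcs $\xi_1,\xi_2$. Put $b_i(g)=\ord g(\xi_i)$, so that
\begin{equation}\label{eq:b}
|b_i(g)-mv_i(g)|\leq m/j\quad\text{for }g\in G_j,\qquad
b_i(g_0)=\dots=b_i(g_r).
\end{equation}
Let $C_i$ be the set of arcs $\xi$ such that $\ord g(\xi)=b_i(g)$ for all
$g\in G_j$, and such that the initial coefficients of $g_0(\xi),\dots,g_r(\xi)$
are homogeneous coordinates of $P_i$. This locally closed cylinder contains
$C(\xi_i,G_j)$, so its codimension is at most $(c+1/j)m$.

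Take an integer $N\geq jm$ greater than all the $b_i(g)$, $g\in G_j$. Let $Z_i$ be
an irreducible component of maximal dimension of the image of $C_i$ in
$(\Omega[t]/t^N)^n$. It is stable under the substitutions $t\mapsto\lambda t$,
$\lambda\in\Omega^\times$, and its elements vanish at $t=0$. Hence its closure
contains $0$.

Let $\mathcal{P}$ be the affine space of $n$-tuples of polynomials in $t$ of degree
less than $2N$. We define
\begin{equation*}
W^\circ:=\{(\tau,\xi)\in\mathbb{G}_m\times\mathcal{P}\mid
\xi(t)\bmod t^N\in Z_1,\ \ \xi(\tau+t)\bmod t^N\in Z_2\},
\end{equation*}
and let $W$ be the closure of $W^\circ$ in $\mathbb{A}^1\times\mathcal{P}$. By the
Chinese remainder theorem, $W^\circ\cong\mathbb{G}_m\times Z_1\times Z_2$. Thus $W$
is irreducible and contains $\mathbb{G}_m\times\{0\}$, so it meets the hyperplane
$\tau=0$. Let $Z\subset\mathcal{P}$ be an irreducible component of this
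intersection. By Krull's theorem $\dim Z=\dim Z_1+\dim Z_2$, and so
\begin{equation}\label{eq:codim}
\codim(Z,\mathcal{P})\leq2(c+1/j)m.
\end{equation}
Divisibility by a monic polynomial is a closed condition. Therefore, at every
point $(\tau,\xi)$ of $W$,
\begin{equation}\label{eq:divides}
t^{b_1(g)}(t-\tau)^{b_2(g)}\ \text{ divides }\ g(\xi(t))\quad\text{for }g\in G_j.
\end{equation}

Define $u_j\in\cS(\kb)$ by letting $2m\,u_j(g)$ be the order in $t$ of $g(\xi(t))$
at the generic point $\xi$ of $Z$. After passing to a subsequence, the $u_j$
converge to some $u\in\cS(\kb)$.

\begin{proposition}\label{average}
We have $u\geq(v_1+v_2)/2$ and $u\in\cV_c(\kb)$.
\end{proposition}

\begin{proof}
The inequality follows from (\ref{eq:b}) and from (\ref{eq:divides}) at $\tau=0$.
Now fix $y\in\kb[x]^n$. We may assume $u(J_y)<\infty$. Then $e:=2m\,u_j(J_y)$ is
less than $2N$ for large $j$. Put $a_i=\min\{2m\,u_j(y_i),2N\}$. Consider the arcs
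which are congruent modulo $t^{2N}$ to a point of $Z$ and satisfy $\ord J_y=e$.
They form a cylinder of codimension $\codim(Z,\mathcal{P})$, which $y$ maps into
$\prod_it^{a_i}\Omega[[t]]$. By Lemma \ref{change} (1) and (\ref{eq:codim}),
\begin{equation*}
\sum_i\min\{u_j(y_i),j\}\leq u_j(J_y)+c+o(1)\quad\text{as }j\to\infty.
\end{equation*}
In the limit, $\sum_iu(y_i)\leq u(J_y)+c$.
\end{proof}

\subsection{Newton polygons and chains of rational curves}

\begin{proposition}\label{chain}
Let $v$ be extremal in $\cV_c(\kb)$, and let $X$ be a projective variety over $\kb$
whose function field embeds in $\kappa(v)$ over $\kb$. Then any two generic points
$P_1,P_2\in X(\Omega)$ are joined by a chain of rational curves in $X_\Omega$.
\end{proposition}

\begin{proof}
Embed $X$ in some $\mathbb{P}^r$ so that it lies in no coordinate hyperplane. By
lifting the ratios of the coordinates to $O_v$ and clearing denominators, we find
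polynomials $\mathbf{g}=(g_0,\dots,g_r)$ of equal value such that these ratios are
the residues of $g_1/g_0,\dots,g_r/g_0$. The points $P_i$ correspond to embeddings
$\kb(X)\to\Omega$. These extend to $\kappa(v)$, which has finite transcendence
degree. We apply the construction of subsection \ref{collision} with $v_1=v_2=v$
and these two embeddings. By Proposition \ref{average} and extremality, $u=v$.
Consequently the non-negative integer
\begin{equation*}
\mu:=2m\,u_j(g_0)-b_1(g_0)-b_2(g_0)
\end{equation*}
is $o(m)$ as $j\to\infty$.

Let $\mathcal{F}$ be a finite set of forms defining $X$. For $F\in\mathcal{F}$ we
have $v(F(\mathbf{g}))>v(g_0)\deg F$. In view of (\ref{eq:b}), we can fix $j$ so
large that, for each $F\in\mathcal{F}$, either $F(\mathbf{g})=0$, or else
$F(\mathbf{g})\in G_j$ and
\begin{equation}\label{eq:gap}
b_i(F(\mathbf{g}))-b_i(g_0)\deg F>\mu\deg F\quad\text{for }i=1,2.
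\end{equation}

Choose $\xi_0\in Z(\Omega)$ with $\ord g_0(\xi_0)=2m\,u_j(g_0)$, and an irreducible
curve in $W$ through $(0,\xi_0)$ which meets $W^\circ$. A branch of this curve is
an $\Omega[[\sigma]]$-point $(\tau,\xi)$ of $W$, with special point $(0,\xi_0)$ and
generic point in $W^\circ$. By (\ref{eq:divides}),
\begin{equation*}
\mathbf{h}(t):=\frac{\mathbf{g}(\xi(t))}{t^{b_1(g_0)}(t-\tau)^{b_2(g_0)}}
\end{equation*}
belongs to $\Omega[[\sigma]][t]^{r+1}$. It has the following properties.
\begin{enumerate}
\item[(a)] The vectors $\mathbf{h}(0)$ and $\mathbf{h}(\tau)$ are non-zero and
represent $P_1$ and $P_2$, by the definition of $W^\circ$.
\item[(b)] The first component of $\mathbf{h}$ has order $\mu$ in $t$ modulo
$\sigma$, by the choice of $\xi_0$.
\item[(c)] For $F\in\mathcal{F}$, the polynomial $F(\mathbf{h}(t))$ vanishes to
order greater than $\mu\deg F$ at $t=0$ and at $t=\tau$, by (\ref{eq:divides}) and
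(\ref{eq:gap}).
\end{enumerate}

Write $\mathbf{h}(t)=\sum_i\mathbf{c}_it^i$, and consider the Newton polygon of the
points $(i,\ord_\sigma\mathbf{c}_i)$. For a rational number $\rho>0$ put
$e(\rho)=\min_i(\ord_\sigma\mathbf{c}_i+i\rho)$. The corresponding face function
\begin{equation*}
\mathbf{h}_\rho(T):=\sigma^{-e(\rho)}\mathbf{h}(\sigma^\rho T)\big|_{\sigma=0}
\in\Omega[T]^{r+1}
\end{equation*}
is non-zero, and defines a morphism $\psi_\rho:\mathbb{P}^1\to\mathbb{P}^r$. By (b),
$e(\rho)\leq\mu\rho$. By (c), the coefficients of $F(\mathbf{h}(\sigma^\rho T))$
have order greater than $\mu\rho\deg F$ in $\sigma$. Hence $F(\mathbf{h}_\rho)=0$
for all $F\in\mathcal{F}$, and the image of $\psi_\rho$ lies in $X_\Omega$.

If the face determined by $\rho$ is a vertex, then $\psi_\rho$ is constant, and its
value depends only on the vertex. If the face is an edge, then $\psi_\rho(0)$ and
$\psi_\rho(\infty)$ are the values attached to its two ends. For large $\rho$ the
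face is the vertex with $i=0$, and the value is $P_1$, by (a). Put
$\rho_0=\ord_\sigma\tau>0$. It follows that the images of the $\psi_\rho$, for
$\rho\geq\rho_0$, form a finite connected chain in $X_\Omega$ which joins $P_1$ to
the image of $\psi_{\rho_0}$.

Since $\tau\equiv0\bmod\sigma$, the same argument applies to the Newton polygon of
$\mathbf{h}(\tau+t)$, and it gives a chain starting at $P_2$. The face function of
$\mathbf{h}(\tau+t)$ at $\rho_0$ is $\mathbf{h}_{\rho_0}(T+\tau_0)$, where $\tau_0$
is the initial coefficient of $\tau$. Thus the second chain also contains the
image of $\psi_{\rho_0}$, and the two chains meet.
\end{proof}

\subsection{Proof of Theorem \ref{rational}}\label{proofrational}

Put $c=A(E)$ and
\begin{equation*}
\mathcal{M}:=\{v\in\cV_c(\kb)\mid v(g)\geq\ord_E(g)\text{ for all }g\in k[x]\}.
\end{equation*}
This set is compact and stable under $\operatorname{Gal}(\kb/k)$, and its elements
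are centered. It is not empty, by Example \ref{divisor}. The Galois orbits in the
countable set $\kb[x]\smallsetminus\{0\}$ are finite. So we can choose summable
weights $\omega_g>0$ on this set which are constant on orbits. The function
\begin{equation*}
\Psi(v):=\sum_{g\neq0}\omega_g\exp(-v(g))
\end{equation*}
is continuous and Galois invariant, and it attains its minimum on $\mathcal{M}$.
If $v_1\neq v_2$ were two minimum points, Proposition \ref{average} would give
$u\in\mathcal{M}$ with $u\geq(v_1+v_2)/2$, and the strict convexity of the
exponential would give $\Psi(u)<\Psi(v_1)$. Hence the minimum point $v$ is unique,
and therefore Galois invariant. It is extremal, because any $u\in\cV_c(\kb)$ with
$u\geq v$ lies in $\mathcal{M}$ and satisfies $\Psi(u)\leq\Psi(v)$.

Let $v_0\in\cV_c(k)$ be the restriction of $v$, and put $\kappa_0=\kappa(v_0)$. For
a finite extension $k'$ of $k$, the ring $O_{v_0}\otimes_kk'$ is the integral
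closure of $O_{v_0}$ in $k'(x)$. Its maximal ideals correspond to the extensions
of $v_0$, and these are conjugate. Since $v$ is invariant, the ring is local. It
follows that $\kappa_0\otimes_k\kb$ is a field, equal to $\kappa(v)$.

We claim that every projective variety $X$ over $k$ with $k(X)\subseteq\kappa_0$
has a $k$-point. Take $X'=Y/\Gamma\to X$ as in (J). For large $e$, the map
$\varphi\mapsto\varphi^{q^e}$ is a $k$-embedding of $k(X')$ into
$k(X)\subseteq\kappa_0$. Thus $X'$ is geometrically integral, and $\kb(X')$ embeds
in $\kappa(v)$ over $\kb$. By Proposition \ref{chain}, any two generic points of
$X'(\Omega)$ are rationally equivalent. By Lemma \ref{esnault}, $X'$ has a
$k$-point, and so does $X$.

These varieties $X$ form a directed system under domination, and the sets $X(k)$
are finite and non-empty. Hence there is a compatible family of $k$-points. The
union of their local rings is a local subring of $\kappa_0$ with residue field $k$.
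It is a valuation ring of $\kappa_0$. Indeed, any
$\varphi\in\kappa_0\smallsetminus k$ is transcendental over $k$, so the projective
line with function field $k(\varphi)$ belongs to the system, and its local ring
contains $\varphi$ or $1/\varphi$. The inverse image of this valuation ring in
$O_{v_0}$ is a valuation ring $O_w$ of $k(x)$ with residue field $k$. Since
$x_i\in\fm_{v_0}\subseteq\fm_w$, it defines a $k$-place of $v_0$. \qed

\section{Main result}

\subsection{The abscissa of convergence}

\begin{theorem}[Main Theorem]\label{main}
Let $\fa\subset\mathbb{F}_q[x_1,\dots,x_n]$ be a non-zero ideal vanishing at the
origin. Then
\begin{equation*}
\lim_{m\to\infty}\frac{\log_qN_m}{m}=n-\lct_0(\fa).
\end{equation*}
The integral $Z(s,\fa)$ converges for $\operatorname{Re}(s)>-\lct_0(\fa)$, diverges
for real $s<-\lct_0(\fa)$, and has a singularity at $s=-\lct_0(\fa)$.
\end{theorem}

\begin{proof}
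Let $T_m$ be the set of $\xi\in(tO)^n$ with $\ord f_i(\xi)\geq m$ for all $i$. Its
measure is $q^{-nm}N_m$, so we must show that $(\codim T_m)/m$ tends to
$\lct_0(\fa)$. We put $G=\{x_1,\dots,x_n,f_1,\dots,f_l\}$.

\textbf{Lower bound for $N_m$.} Let $E$ be a divisor over the origin, and let
$0<\varepsilon<1$. We apply Corollary \ref{cylinder}, with $L=k$, to the valuation
$v_0$ of Theorem \ref{rational}, at the scale
$m'=\lceil m/(\ord_E(\fa)-\varepsilon)\rceil$. For large $m$ we obtain a cylinder
$C(\xi,G)\subseteq T_m$ of codimension at most $(A(E)+\varepsilon)m'$. Letting
$\varepsilon\to0$ and varying $E$, we get
\begin{equation*}
\limsup_{m\to\infty}\frac{\codim T_m}{m}\leq\lct_0(\fa).
\end{equation*}

\textbf{Upper bound for $N_m$.} Let $0\leq c<\lct_0(\fa)$, and consider the compact
set
\begin{equation*}
\mathcal{K}:=\{v\in\cS(k)\mid v(f_i)\geq1\text{ for all }i\}.
\end{equation*}
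Suppose that some $v\in\mathcal{K}$ lies in $\cV_c(k)$. The ring $O_v$ contains the
local ring of the origin. Choose a valuation ring of $\kappa(v)$ dominating the
image of this local ring, and embed its residue field in $\Omega$. This gives an
$\Omega$-place of $v$. Corollary \ref{cylinder} then produces cylinders in
$(t\Omega[[t]])^n$, of codimension at most $(c+\varepsilon)m$, on which
$\ord f_i\geq(1-\varepsilon)m$ for all $i$. For small $\varepsilon$ this
contradicts Lemma \ref{zhu}.

Hence each $v\in\mathcal{K}$ satisfies $\sum_iv(y_i)>v(J_y)+c$ for some
$y\in k[x]^n$. By compactness, $\mathcal{K}$ is covered by finitely many open sets
of the form
\begin{equation*}
\{v\mid v(y_1)>\alpha_1,\ \dots,\ v(y_n)>\alpha_n,\ v(J_y)<\beta\},
\qquad\sum_i\alpha_i-\beta>c,
\end{equation*}
with real $\alpha_i$ and $\beta$. For $\xi\in T_m$, the map $g\mapsto\ord g(\xi)/m$
belongs to $\mathcal{K}$. Thus $T_m$ is covered by $O(m)$ cylinders, each defined by
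conditions $\ord y_i>\alpha_im$ and $\ord J_y=e$, with $e<\beta m$. By Lemma
\ref{change} (1), each of them has measure $O(q^{-cm})$. Therefore
$\liminf_m(\codim T_m)/m\geq c$, and the limit formula follows.

Finally, $Z(s,\fa)$ is a power series in $q^{-s}$ with non-negative coefficients.
For real $s<0$ it converges if and only if $\sum_mq^{-nm}N_mq^{-ms}$ does. This
gives the abscissa of convergence, which is a singular point by Pringsheim's
theorem.
\end{proof}

\subsection{Two consequences}

The first consequence says that the jets through a rational point are, to first
order, as numerous over the fixed field $k$ as their dimension predicts.

\begin{corollary}
Let $d_m$ be the dimension of the algebraic set of zeros of $\fa$ in
$(t\kb[t]/t^m)^n$. Then $N_m=q^{d_m+o(m)}$.
\end{corollary}

\begin{proof}
Lemma \ref{zhu} gives $d_m\leq(n-\lct_0(\fa))m$. Corollary \ref{cylinder}, applied
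to the valuations $\ord_E$ with $L=\Omega$, gives the opposite inequality up to
$o(m)$. The result now follows from Theorem \ref{main}.
\end{proof}

For $a\in k^n$, let $\lct_a(\fa)$ denote the log canonical threshold at $a$, with
the value $\infty$ if $a$ is not a zero of $\fa$.

\begin{corollary}\label{chevalley}
Suppose that $f_1,\dots,f_l$ are forms of degree $d$, and that $\lct_0(\fa)<n/d$.
Then there is a point $a\in k^n\smallsetminus\{0\}$ with
$\lct_a(\fa)=\lct_0(\fa)$.
\end{corollary}

\begin{proof}
Let $Z_a(s)$ be the integral of $\max_i|f_i|^s$ over $a+(tO)^n$. By homogeneity,
for real $s$,
\begin{equation*}
Z_0(s)=\sum_{j\geq1}q^{-j(n+ds)}\sum_{a\in k^n\smallsetminus\{0\}}Z_a(s).
\end{equation*}
Applying Theorem \ref{main} at each zero of $\fa$ in $k^n$, we obtain
$\lct_0(\fa)=\min\{n/d,\ \min_{a\neq0}\lct_a(\fa)\}$.
\end{proof}

The arcs in Lemma \ref{zhu} are cut out by $n+l(m-1)$ equations, so that
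$\lct_0(\fa)\leq l$. Thus the hypothesis of Corollary \ref{chevalley} holds when
$ld<n$, and we recover Chevalley's theorem for forms of equal degree, with a
prescribed threshold at the zero. The corollary also applies to systems with
arbitrarily many equations.

\end{document}
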